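# Freedom of minimal hypersurfaces in closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** Every closed Riemannian manifold contains a closed minimal hypersurface, possibly singular. For surfaces, C. Croke and M. Gromov showed that the smallest one is bounded in terms of the area. It has been asked whether the volume, or the diameter, gives such a bound in higher dimensions. We show that the answer is negative on every closed manifold of dimension at least 3: there are metrics of unit volume and small diameter all of whose minimal hypersurfaces have arbitrarily large area. The metrics come from the Heisenberg twist of I. Babenko and M. Katz, inserted along a graph which carries the fundamental group. The hypersurfaces may be null-homologous, so the calibration is built from the translates of the hypersurface itself. The same argument gives cubic area growth for all minimal surfaces in the Heisenberg group. From dimension 6 on, positive scalar curvature does not restore the bound.

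## 1. Introduction

We show that every closed manifold $X$ of dimension $n\ge3$ carries metrics of arbitrarily small volume in which
$$area(\Sigma)>1\tag{1.1}$$
for every closed minimal hypersurface $\Sigma\subset X$. No assumption is made on the homology class, the embeddedness or the index of $\Sigma$. The theorems are stated in section 1.5.

For $n=2$ there are no such metrics, since a closed surface contains a closed geodesic of length at most $C\sqrt{area}$ ([6], [10]).

Manifolds are connected, and *area* means $(n-1)$-dimensional volume. By a *minimal hypersurface* we mean a nonzero stationary integral $(n-1)$-varifold, and its area is its mass. This includes immersed and one-sided minimal hypersurfaces, as well as the singular ones given by min-max theory. We set
$$\mathcal A(g)=\inf_\Sigma area(\Sigma),\tag{1.2}$$
where $\Sigma$ runs over all minimal hypersurfaces of $(X,g)$. This number is finite by the theorem of F. Almgren and J. Pitts [22].

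**1.1 The origin of the problem.** Gromov [10] asked whether the volume bounds the length of the shortest closed geodesic. A. Nabutovsky and R. Rotman [19] proved such a bound for stationary 1-cycles in all dimensions. For minimal hypersurfaces the corresponding inequality would be
$$\mathcal A(g)\le C(X)\,vol(g)^{\frac{n-1}{n}}.\tag{1.3}$$
In [20] they obtained curvature-free bounds for minimal submanifolds, which involve homological filling functions besides the volume or the diameter. The same is true of the recent free boundary estimates of T. Zhang and Z. Zhu [27]. The problem is whether these additional data can be dispensed with (*cf.* L. Guth [12], [13]). To our knowledge it was not decided for any closed manifold of dimension at least 3.

**1.2 Known upper bounds.** P. Glynn-Adey and Y. Liokumovich [9] and S. Sabourau [23] proved (1.3) under nonnegative Ricci curvature. By [9] it also holds in each conformal class, with a constant depending on the class. In dimension 3, scalar curvature at least 6 gives a minimal surface of area at most $4\pi$, by work of F. Marques and A. Neves [17] and A. Song [25].

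**1.3 Known lower bounds.** The min-max *width* is not bounded by the volume. See P. Papasoglu and E. Swenson [21], and, for sweepouts of Berger spheres by 2-spheres, L. Ambrozio and R. Montezuma [1]. Large width does not exclude small minimal hypersurfaces. For instance, a metric modelled on a graph has them in its necks.

The closest result is due to M. Fraczyk and B. Lowe [8]. They bound the volume of minimal submanifolds of low codimension in closed octonionic hyperbolic manifolds from below, linearly in the ambient volume. Thus in dimension 16 the constant in (1.3) cannot depend on the dimension alone. Their manifolds have unbounded topology, so (1.3) for a given manifold, such as a sphere, is unaffected.

**1.4 The Heisenberg twist.** Babenko and Katz [2], following Gromov and L. Bérard Bergery and Katz [3], use the metric
$$dx^2+dy^2+(dz-x\,dy)^2$$
on a long cylinder $T^2\times[0,j]$, which they double by folding the coordinate $x$. The off-diagonal term costs no volume, but it makes a transverse surface expensive. They insert such cylinders along curves generating the first homology, and estimate the systole of codimension one by a calibration. Our metrics rest on this idea. Stretching a contact direction was used earlier to produce large eigenvalues [4].

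**1.5 Statement of results.**

**Theorem 1.** *Let $X$ be a closed manifold of dimension $n\ge3$. There are constants $c,C>0$ and, for each $T\ge1$, a smooth metric $h_T$ on $X$ such that*
$$cT\le vol(h_T)\le CT,\qquad diam(h_T)\le C,\qquad \mathcal A(h_T)\ge cT .$$
*After rescaling to unit volume, the diameter tends to $0$ and $\mathcal A$ tends to infinity as $T\to\infty$.*

Thus (1.3) fails on every such manifold, and no function of the volume and the diameter bounds $\mathcal A$.

**Theorem 2.** *There is $c>0$ with the following property. In the 3-dimensional Heisenberg group with the metric of section 1.4, a minimal surface in a ball of radius $R\ge1$, passing through its center and without boundary in the ball, has area at least $cR^3$.*

The exponent is attained by vertical planes. Area growth of minimal graphs in this space was studied by J. Manzano and B. Nelli [16]. Theorem 2 assumes neither a graph nor stability.

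**Theorem 3.** *Every compact homogeneous Riemannian $n$-manifold, $n\ge2$, satisfies $\mathcal A\ge c_n\,vol/diam$.*

**Theorem 4.** *For $n\ge6$, the manifold $S^3\times S^2\times T^{n-5}$ carries metrics of unit volume whose scalar curvature and whose invariant $\mathcal A$ are both arbitrarily large.*

We do not treat minimal submanifolds of higher codimension, nor the analogue of Theorem 4 in dimensions 4 and 5.

**1.6 The construction.** A closed form chosen in advance gives no information on a null-homologous hypersurface $\Sigma$. We use instead the unions of small translates of $\Sigma$. The unit normals of their boundaries form a vector field of nonpositive divergence, which serves as a calibration. Together with the commutator relation of the group, it forces $\Sigma$ to have large area as soon as it enters the twisted region.

It remains to make every minimal hypersurface enter that region. Disjoint tubes as in [2] will not do, since a small hypersurface can enclose one of them. We therefore twist a connected neighborhood of a graph, whose complement is built of handles of index at most $n-2$. A conformal factor makes the complement mean convex, and it then contains no closed minimal hypersurface.

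The calibration is constructed in section 2. In section 3 we obtain the local area estimate and Theorem 2. The twisted handlebody is built in section 4 and inserted in $X$ in section 5, proving Theorem 1. Theorems 3 and 4 are proved in section 6.

## 2. Parallel sets, the maximum principle, and calibration

Let $U$ be an open subset of a Riemannian $n$-manifold. A nonzero integral $(n-1)$-varifold $V$ in $U$ is called a *$\Lambda$-hypersurface* if
$$\Big|\int div_P\,\xi\ dV\Big|\le\Lambda\int|\xi|\,dV$$
for all vector fields $\xi$ compactly supported in $U$. Here $P$ is the tangent plane. We write $\Sigma$ for the support of $V$ in $U$.

For a function $f$, let $\tau(f)$ be the sum of the $n-1$ smallest eigenvalues of its Hessian. Where $df\neq0$, let
$$H_f=div\big(\nabla f/|\nabla f|\big)$$
be the mean curvature of the level sets. In the metric $e^{2\psi}g$ this quantity becomes
$$e^{-\psi}\Big(H_f+(n-1)\frac{\langle\nabla\psi,\nabla f\rangle}{|\nabla f|}\Big).\tag{2.1}$$
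Similarly, a minimal hypersurface for $e^{2\psi}g$ is a $\Lambda$-hypersurface for $g$, with $\Lambda=(n-1)\sup|\nabla\psi|$.

The following two facts are standard. Part (b) is the maximum principle in the form given by B. White [26].

**Lemma 2.1.** *Let $V$ be a $\Lambda$-hypersurface in $U$.*

*(a) If $K\subset U$ is compact and $\delta$ is small enough, the points of $K$ within distance $2\delta$ of $\Sigma$ form a set of volume at most $C_n\,\delta\,area(V)$.*

*(b) If $f$ is smooth and $f|_\Sigma$ has a local maximum at $p$, then $\tau(f)\le\Lambda|\nabla f|$ at $p$. If moreover $df(p)\ne0$, then $H_f(p)\le\Lambda$.*

*Proof.* By the monotonicity formula [24], small $\delta$-balls centered on $\Sigma$ near $K$ contain area at least $c_n\delta^{n-1}$. Take a maximal disjoint family of them. The concentric $4\delta$-balls cover the set in (a), and the estimate follows.

Suppose the first assertion of (b) fails. Subtracting the fourth power of the distance to $p$, we make the maximum strict. Let $\chi$ be nondecreasing and vanish exactly on $(-\infty,f(p)-\epsilon]$. For small $\epsilon$, the field $\xi=\chi(f)\nabla f$ near $p$ has compact support on $\Sigma$. Wherever $\chi(f)>0$ it satisfies
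$$div_P\,\xi\ge\chi(f)\tau(f)>\Lambda|\xi|,$$
which is a contradiction. The second assertion follows by applying the first to $e^{\lambda f}$ and letting $\lambda\to\infty$. ∎

Now let $(Y,g)$ be a Riemannian $n$-manifold. Suppose that $Y$ has a complete auxiliary metric $g_0$, with distance $d_0$, such that:

$(*)$ *for all $p,q\in Y$ there is an isometry $\gamma$ of $g$ with $\gamma q=p$ and $d_0(\gamma x,x)\le d_0(p,q)$ for every $x\in Y$.*

For example, $Y$ can be a Lie group, with $g$ left-invariant, $g_0$ right-invariant and $\gamma=pq^{-1}$. Gradients, norms and volumes in the next lemma refer to $g$. Its constant does not depend on how $g$ compares with $g_0$.

**Lemma 2.2.** *Let $V$ be a $\Lambda$-hypersurface in $U\subset Y$, and put $u=d_0(\cdot,\Sigma)$. Let $\Omega\subset U$ be an open set each of whose points has a $d_0$-nearest point in $\Sigma$. Let $f=F(u)$, where $F$ is Lipschitz and nonincreasing with values in $[0,1]$. Then for every Lipschitz $\phi:\Omega\to[0,1]$ with compact support,*
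$$\int\phi\,|\nabla f|\ \le\ C_n\,area(V)+\int f\,\big(|\nabla\phi|+\Lambda\phi\big).\tag{2.2}$$

*Proof.* On $\Omega\setminus\Sigma$ the function $u$ is locally semiconcave, and $|du|_{g_0}=1$ wherever it is differentiable [15]. By Alexandrov's theorem [7] it has a second order expansion at almost every point $p$.

Fix such a point. Let $q\in\Sigma$ be nearest to $p$, and take $\gamma$ as in $(*)$. Then $\gamma\Sigma$ passes through $p$, and $u\le u(p)$ on $\gamma\Sigma$. In a chart, subtract $\epsilon|x-p|^2$ from the Taylor polynomial of $u$. The resulting function is at most $u$ near $p$, so its restriction to $\gamma\Sigma$ has a local maximum at $p$. Since $\gamma V$ is a $\Lambda$-hypersurface, Lemma 2.1(b) applies. Letting $\epsilon\to0$, we find that $H_u\le\Lambda$ almost everywhere.

Next we show that the field $\nu=\nabla u/|\nabla u|$ satisfies
$$div\,\nu\le\Lambda\quad\text{on }\Omega\setminus\Sigma\tag{2.3}$$
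in the sense of distributions. Work in a small chart, where $|\nabla u|>t_0>0$ almost everywhere. Put $A(\xi)=\theta(|\xi|)\,\xi/|\xi|$, where $\theta$ is smooth, nondecreasing, zero near $0$ and equal to 1 on $[t_0,\infty)$. The derivative $DA$ is bounded, symmetric and positive semidefinite.

The mollifications $u_k$ of $u$ have Hessians uniformly bounded above. Their first and second derivatives converge almost everywhere to the coefficients of the expansion of $u$. Hence
$$div\,A(\nabla u_k)=tr\big(DA(\nabla u_k)\,Hess\,u_k\big)$$
is uniformly bounded above and converges almost everywhere to $H_u$. Also $A(\nabla u_k)\to\nu$ boundedly. Fatou's lemma gives (2.3).

Finally, let $\chi_\delta$ be the piecewise linear function of the $g$-distance to $\Sigma$ which is $0$ up to distance $\delta$ and $1$ from distance $2\delta$ on. Test (2.3) against $\phi f\chi_\delta$. Since $\langle\nu,\nabla f\rangle=-|\nabla f|$, we obtain
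$$\int\phi\chi_\delta|\nabla f|\le\int\phi\,|\nabla\chi_\delta|+\int f\big(|\nabla\phi|+\Lambda\phi\big).$$
By Lemma 2.1(a), the first term on the right is at most $C_n\,area(V)$ for small $\delta$, and $\Sigma$ has zero volume. Letting $\delta\to0$ proves (2.2). ∎

**Remark 2.3.** If $g=g_0$ is Euclidean, (2.3) is the familiar mean concavity of the parallel sets of a minimal hypersurface, as in the Heintze–Karcher inequality. The Ricci curvature of our metrics is very negative, so the parallel sets for $g$ itself are of no use here.

## 3. Area in the Heisenberg group and in its fold

Let $G$ be a simply connected nilpotent Lie group of dimension $m$ and step $s$. Fix left-invariant fields $E_1,\dots,E_d$ which generate its Lie algebra, a left-invariant metric $g_1$, and a right-invariant metric $g_0$. Let $B_\rho$ be the $g_0$-ball of radius $\rho$ about the identity.

We use the ball-box form of Chow's theorem ([11], [18]). For small $r$, every $\gamma\in B_r$ is a product of elements $\exp(t_jE_{i_j})$ with $\sum|t_j|\le Cr^{1/s}$. In the Heisenberg group this is the fact that a central element is a commutator.

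**Proposition 3.1.** *Given $R$ and $\Lambda$, there is $c>0$ with the following property. Let $g\ge g_1$ be a left-invariant metric with $|E_i|_g\le1$ for all $i$. Then every $\Lambda$-hypersurface $V$ of $(B_R,g)$ whose support contains the identity satisfies*
$$area_g(V)\ge c\,vol_g(B_R).$$

*Proof.* Fix a Haar measure $dp$. It is bi-invariant, and $dvol_g=J\,dp$ for a constant $J$. Set
$$a=area_g(V)/J,\qquad u=d_0(\cdot,\Sigma),\qquad \mu(r,\rho)=\big|\{u\le r\}\cap B_\rho\big|,$$
where $|\cdot|$ denotes Haar measure. We must bound $a$ from below. The constants below are independent of $g$ and $V$.

Lemma 2.2 applies with $\Omega=B_{R/2}$, since $\Sigma$ contains the identity. Put $N=sm+1$ and $\sigma=R/(16N)$. We consider radii $\rho$ with $\rho+2\sigma<R/2$, and values of $r$ which are small compared with $\sigma^s$.

Let $f_r$ be the piecewise linear function of $u$ equal to $1$ for $u\le r$ and to $0$ for $u\ge2r$. Take $\phi$ equal to $1$ on $B_{\rho+\sigma}$ and supported in $B_{\rho+2\sigma}$. Since $g\ge g_1$, we can arrange that $|\nabla\phi|_g\le C$. Dividing (2.2) by $J$ gives
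$$\int_{B_{\rho+\sigma}}|\nabla f_r|_g\,dp\le C\big(a+\mu(2r,\rho+2\sigma)\big).\tag{3.1}$$

The flow of $E_i$ consists of right translations, so it preserves $dp$. Moreover $|E_if_r|\le|\nabla f_r|_g$. By Chow's theorem, every $\gamma\in B_{Cr}$ therefore satisfies
$$\int_{B_\rho}|f_r(p\gamma)-f_r(p)|\,dp\le C'r^{1/s}\int_{B_{\rho+\sigma}}|\nabla f_r|_g\,dp.\tag{3.2}$$
(Such translation estimates are a standard tool for isoperimetry on groups, *cf.* [5].)

Let $p\in B_\rho$ satisfy $2r<u(p)\le4r$. Then $f_r(p)=0$. On the other hand, $f_r=1$ on the $g_0$-ball of radius $r$ about a nearest point of $\Sigma$. That ball has measure at least $cr^m$ and lies in $p\,B_{Cr}$. Averaging (3.2) over $\gamma\in B_{Cr}$ and using (3.1), we obtain
$$\big|\{2r<u\le4r\}\cap B_\rho\big|\le Cr^{1/s}\big(a+\mu(2r,\rho+2\sigma)\big).$$
Apply this with $r/4,r/8,\dots$ in place of $r$, and add. Since $|\Sigma|=0$, we get
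$$\mu(r,\rho)\le Cr^{1/s}\big(a+\mu(r,\rho+2\sigma)\big).\tag{3.3}$$

Iterating (3.3) $N$ times, starting from $\rho=R/4$, yields
$$cr^m\le|B_r|\le\mu(r,R/4)\le C\big(a+r^{m+1/s}\big).$$
For a sufficiently small fixed $r$, this gives $a\ge c>0$. ∎

**3.2 The two models.** On $\mathbf R^n$ with coordinates $(x,y,z,w)$, where $w\in\mathbf R^{n-3}$, consider for $T\ge1$ the metrics
$$g_T=dx^2+dy^2+|dw|^2+T^2\alpha^2,\tag{3.4}$$
where either
$$\alpha=dz-x\,dy\qquad\text{or}\qquad\alpha=\frac{dz-x^2dy}{\sqrt{1+4x^2}}.$$
We call these the *straight* and the *folded* model. The straight model is the metric of section 1.4, rescaled and multiplied by a flat factor. The folded model is invariant under $x\mapsto-x$. It is a smooth version of the fold in [2], and is needed only for nonorientable manifolds.

Both models have the following properties.

(i) The volume form is $T$ times a fixed smooth density, and $g_T\ge g_1$.

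(ii) There is an orthonormal frame whose coefficients are locally bounded in $C^1$, uniformly in $T$. Its first $n-1$ fields are independent of $T$ and span $\ker\alpha$.

(iii) The distribution $\ker\alpha$ is bracket generating. By Chow's theorem, a compact subset of a connected open set $O$ has bounded diameter in $(O,g_T)$, uniformly in $T$.

**Corollary 3.3.** *Given a compact set $K\subset\mathbf R^n$ and numbers $r,\Lambda>0$, there is $c>0$ with the following property, in either model and for all $T\ge1$. If $V$ is a $\Lambda$-hypersurface for $g_T$ in the Euclidean $r$-ball about $p\in K$, and $p\in\Sigma$, then $area(V)\ge cT$.*

*Proof.* The straight model is a left-invariant metric on the product of the Heisenberg group with $\mathbf R^{n-3}$. The unit fields $\partial_x$, $\partial_y+x\partial_z$ and $\partial_{w_i}$ generate the Lie algebra. We translate $p$ to the identity and apply Proposition 3.1, with $R$ small in terms of $K$ and $r$.

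For the folded model, add a coordinate $v$. The fields
$$\partial_x,\qquad \partial_y+x\partial_v+x^2\partial_z,\qquad \partial_{w_i},\qquad Z_1=\partial_v+2x\partial_z,\qquad Z_2=\partial_z$$
form a left-invariant frame on the product of the Engel group with $\mathbf R^{n-3}$. The fields preceding $Z_1$ generate the Lie algebra. Declare the frame orthonormal after dividing $Z_1$ and $Z_2$ by $T$. The volume density is then $T^2$.

The field $\partial_v=Z_1-2xZ_2$ is a Killing field of length $\ell=T\sqrt{1+4x^2}$. Forgetting $v$ is a Riemannian submersion onto the folded model. The first variation of the inverse image of $V$ is computed, by integrating in $v$, from that of the area of $V$ weighted by $\ell$. Since $|\nabla\log\ell|\le1$, the inverse image is a $(\Lambda+1)$-hypersurface. Its part with $|v|\le1$ has area at most $CT\,area(V)$. By Proposition 3.1 this is at least $cT^2$. ∎

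*Proof of Theorem 2.* Take the straight model with $n=3$, and place the center of the ball at the origin. The dilation $\delta_T(x,y,z)=(Tx,Ty,T^2z)$ satisfies $\delta_T^*g_1=T^2g_T$. By (iii), it maps the Euclidean unit ball into the $g_1$-ball of radius $C_0T$, for some constant $C_0$.

If $R\ge C_0$, take $T=R/C_0$. Corollary 3.3 gives area at least $T^2\cdot cT$. For $1\le R\le C_0$, apply the corollary with $T=1$ and a small ball. ∎

## 4. Construction on a handlebody

By a *handlebody of genus $k$* we mean an $n$-ball with $k$ handles of index 1 attached. Its diffeomorphism type is determined by $k$ and by whether it is orientable.

**4.1 The graph.** In the $(x,y)$-plane consider the unit circles centered at $(1,3i/2)$, for $i=0,\dots,k$. Only consecutive circles meet, and they meet transversely.

On each circle the integrals of $x\,dy$ and of $x^2dy$ are nonzero. Let $e=1$ in the straight model and $e=2$ in the folded one. We lift each circle to a closed curve in $\{w=0\}$ by letting $z'$ be $x^ey'$ minus its mean value. Then $\alpha$ does not vanish on the velocity of the lift. Translating the lifts in the $z$-direction, we make consecutive ones intersect.

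In the folded model we also pass to the quotient of $\mathbf R^n$ by
$$(x,y,z,w)\mapsto(-x,y,z+L,w).$$
This map preserves $g_T$ and the Euclidean metric. We take $L$ so large that the lifts embed in the quotient. We add to them the image of the $z$-axis, which is an orientation-reversing circle meeting the first lift.

In either case we have circles $C_1,\dots,C_l$ transverse to $\ker\alpha$. Their union $\Gamma$ is a connected graph whose vertices are double points. After a $C^1$-small perturbation, the two branches at each vertex are straight segments with distinct directions. A regular neighborhood of $\Gamma$ is a handlebody of genus at least $k$. It is orientable in the straight model and nonorientable in the folded one.

**4.2 The distance functions.** Fix a small $t>0$, independent of $T$. Let $f_i$ be the Euclidean distance to $C_i$, modified where it exceeds $7t$ so as to be smooth off $C_i$, at least $7t$ there, and constant outside the $8t$-neighborhood. Put
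$$d=\min_if_i,\qquad K=\{t\le d\le6t\}.$$
We call an index $i$ *active* at $p$ if $f_i(p)=d(p)$. For small $t$ the following two properties hold.

(a) There is a vector field $\Xi$ near $K$ with $df_i(\Xi)>0$ whenever $i$ is active.

Indeed, near a vertex we take the radial field, as both distance functions are homogeneous there. Elsewhere only one index is active, and we take the Euclidean gradient of that $f_i$. These fields are patched by a partition of unity.

(b) There are $c_1,C_1>0$, independent of $T$, such that for the metric $g_T$,
$$|\nabla f_i|\ge c_1,\qquad H_{f_i}\le C_1\qquad\text{on }\{t\le f_i\le6t\}.\tag{4.1}$$

Indeed, $df_i$ annihilates the direction tangent to $C_i$ at the nearest point, while $\alpha$ does not. Hence $df_i$ does not vanish on $\ker\alpha$. Both bounds now follow from properties (i) and (ii) of section 3.2.

The function $d$ has creases. A smoothing independent of $T$ would in general have level sets tangent to $\ker\alpha$, and (4.1) would be lost. We therefore smooth at a scale $\kappa$ depending on $T$, setting
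$$f=-\kappa\log\sum_ie^{-f_i/\kappa}.\tag{4.2}$$
Then $d-\kappa\log l\le f\le d$. Off $\Gamma$ we have $|\nabla f|\le C$, uniformly in $T$ and $\kappa$.

**Lemma 4.3.** *Let $\lambda=C_1/c_1$. For each $T$ and all sufficiently small $\kappa$, the function $f$ has no critical points on $K$, and for the metric $g_T$,*
$$H_f<(n-1)\lambda\,|\nabla f|\quad\text{on }K.\tag{4.3}$$

*Proof.* With the weights $\pi_i=e^{(f-f_i)/\kappa}$, whose sum is 1, we have
$$df=\sum\pi_i\,df_i,\qquad Hess\,f=\sum\pi_i\,Hess\,f_i-\frac1\kappa\sum\pi_i\,(df_i-df)^2.\tag{4.4}$$

Fix $T$, and suppose that the lemma fails at points $p_\kappa\in K$ for a sequence $\kappa\to0$. We may assume that the points converge to some $p$ and that the weights converge. The limit weights, still denoted $\pi_i$, are supported on indices active at $p$. By (a), the limit covector $\eta=\sum\pi_i\,df_i(p)$ is positive on $\Xi$, hence nonzero. Recall that $|\nabla f|H_f$ is the trace of $Hess\,f$ on $\ker df$.

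**Case 1.** Some $df_i(p)$ with $\pi_i>0$ is not proportional to $\eta$. Then the trace of the last term in (4.4) tends to $-\infty$. Hence $H_f(p_\kappa)\to-\infty$.

**Case 2.** We have $df_i(p)=b_i\eta$ whenever $\pi_i>0$. Then $b_i>0$ by (a), and $\sum\pi_ib_i=1$. Discarding the last term in (4.4) and using (4.1), we find
$$\limsup H_f(p_\kappa)\le\sum\pi_ib_iH_{f_i}(p)\le C_1,\qquad|\eta|=\sum\pi_i|\nabla f_i(p)|\ge c_1 .$$

In both cases (4.3) holds at $p_\kappa$ for small $\kappa$, which is a contradiction. ∎

**4.4 The twisted handlebody.** For each $T$, fix $\kappa$ as in Lemma 4.3, with $\kappa\log l<t/10$ and $df(\Xi)>0$ on $K$. Then
$$N=\{f\le5t\}$$
is a smooth regular neighborhood of $\Gamma$.

Let $\beta$ be a fixed smooth nondecreasing function, with $\beta=0$ on $(-\infty,2t]$ and $\beta'=\lambda$ on $[3t,\infty)$. We give $N$ the metric
$$\hat g_T=e^{-2\beta(f)}g_T.\tag{4.5}$$

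**Proposition 4.5.** *There is $c>0$, independent of $T$, such that:*

*(A) a minimal hypersurface for $\hat g_T$ in $\{f<4t\}$ whose support meets $\{f\le3t\}$ has area at least $cT$;*

*(B) for the metric $\hat g_T$ we have $H_{-f}>0$ on $\{3t\le f\le5t\}$.*

*Proof.* The function $\beta(f)$ and its $g_T$-gradient are bounded on $N$, uniformly in $T$. Hence a minimal hypersurface for $\hat g_T$ is a $\Lambda$-hypersurface for $g_T$, with $\Lambda$ independent of $T$, and its two areas are comparable. The set $\{f<4t\}$ contains a Euclidean ball of fixed radius about each point of $\{f\le3t\}$. Thus (A) follows from Corollary 3.3.

Assertion (B) follows from (2.1) and (4.3). ∎

## 5. Construction on a closed manifold

That handles of index at most $n-2$ can be made mean convex is due to H. B. Lawson and M.-L. Michelsohn [14]. We are free to change the ambient metric, so a conformal factor will suffice.

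*Proof of Theorem 1.* Choose a self-indexing Morse function on $X$ with a single local maximum. Cutting at the level $n-\frac32$, we write $X$ as the union of a handlebody and a manifold $W$. The critical points in $W$ have index at most $n-2$.

The fundamental group of the handlebody maps onto that of $X$. Hence the handlebody is orientable exactly when $X$ is. Its genus can be increased at will, by creating pairs of critical points of indices $n-2$ and $n-1$.

We use the straight model if $X$ is orientable and the folded model otherwise. Taking $k$ large in section 4.1, we may then identify the handlebody with $N$, so that
$$X=N\cup W .$$

**The barrier.** Extend $-f$ from $\{3t\le f\le5t\}$ to a smooth function $\Phi$ on
$$X_+=\{3t\le f\le5t\}\cup W .$$
Using the Morse function, we arrange that $\Phi<-5t$ in the interior of $W$, and that all critical points of $\Phi$ are nondegenerate of index at most $n-2$. Near a critical point of index $j$, choose coordinates in which
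$$\Phi=const-\sum_{i\le j}x_i^2+n\sum_{i>j}x_i^2 .$$
Extend $\hat g_T$ to a metric $g'$ on $X$ which is Euclidean in these coordinates. Near the critical points we then have
$$\tau(\Phi)\ge-2(n-2)+2n>0.\tag{5.1}$$
In particular, $H_\Phi>0$ at the regular points nearby.

Let $b$ be a smooth nondecreasing function with $b=0$ on $[-4t,\infty)$ and $b'=B$ on $(-\infty,-\frac92t]$. Define
$$h_T=e^{2b(\Phi)}g'\quad\text{on }X_+,\qquad h_T=\hat g_T\quad\text{on }\{f\le4t\}.$$
The two definitions agree on the overlap.

By (2.1), this conformal change preserves the inequality $H_\Phi>0$ wherever it holds for $g'$. This covers the collar $\{3t\le f\le5t\}$, by Proposition 4.5(B), and the regular points near the critical ones. The rest of $W$ is a compact set on which $d\Phi\ne0$. There (2.1) gives $H_\Phi>0$ once $B$ is large enough, depending on $T$.

At a critical point the conformal change does not alter the Hessian as a bilinear form. Thus, for the metric $h_T$,
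$$H_\Phi>0\ \text{ at regular points of }\Phi,\qquad\tau(\Phi)>0\ \text{ at critical points}.\tag{5.2}$$

**The area.** Let $V$ be a minimal hypersurface of $(X,h_T)$. If its support avoided $\{f\le3t\}$, it would be a compact subset of the interior of $X_+$. At a point of the support where $\Phi$ is largest, (5.2) would contradict Lemma 2.1(b) with $\Lambda=0$.

Hence the support meets $\{f\le3t\}$. By Proposition 4.5(A), $area(V)\ge cT$.

**The volume and the diameter.** On $N$ we have $h_T\le g_T$, with equality on $\{d\le2t\}$. By property (i) of section 3.2, the volume of $N$ lies between $cT$ and $CT$.

The set $\{f\le\frac92t\}$ is contained in a fixed compact subset of the connected open set $\{d<5t\}\subset N$. By property (iii), its diameter is at most $C$.

On the rest of $X$, lengths for $g'$ are multiplied by at most $\exp(-B|\Phi+\frac92t|)$, and $-\frac92t$ is a regular value of $\Phi$. Increasing $B$, we may therefore assume that this part has volume at most 1 and lies within distance 1 of $\{f\le\frac92t\}$. This gives the three estimates of the theorem.

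Rescaling to unit volume multiplies lengths by a factor comparable to $T^{-1/n}$. The diameter is then at most $CT^{-1/n}$, while $\mathcal A\ge cT^{1/n}$. Theorem 1 is proved. ∎

**Remark 5.1.** The hypothesis $n\ge3$ enters through the twist, which needs three coordinates. Codimension one enters in (2.3), where the level sets of $u$ have the same dimension as $\Sigma$, and again in (4.3), where only their mean curvature is controlled.

## 6. Homogeneous metrics and positive scalar curvature

*Proof of Theorem 3.* Let $G$ be the identity component of the isometry group of $(X,g)$, endowed with a bi-invariant metric. Let $g_0$ be the quotient metric on $X$. Then $d_0(p,q)$ is the least distance from the identity of an element of $G$ taking $q$ to $p$. Hence $(*)$ holds.

We first recall the Poincaré inequality
$$\frac1{vol(X)}\int_X\!\int_X|f(p)-f(q)|\,dp\,dq\le diam(X)\int_X|\nabla f|.\tag{6.1}$$
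To prove it, fix $o\in X$ and $\gamma\in G$, and join $o$ to $\gamma o$ by a minimizing geodesic. For $\eta\in G$, bound $|f(\eta\gamma o)-f(\eta o)|$ by the integral of $|\nabla f|$ along the $\eta$-translate of this geodesic. Each point of the geodesic is uniformly distributed in $X$ as $\eta$ varies. Averaging over $\eta$, and then over $\gamma$, gives (6.1).

Let $V$ be a minimal hypersurface and let $u=d_0(\cdot,\Sigma)$. The level sets of $u$ have zero volume. Hence there is $r$ such that $\{u\le r\}$ has half the volume of $X$. Let $f=F(u)$ approximate the characteristic function of this set.

Lemma 2.2, with $\phi=1$ and $\Lambda=0$, gives $\int|\nabla f|\le C_n\,area(V)$. The left side of (6.1) tends to $\frac12vol(X)$. Therefore
$$\tfrac12\,vol(X)\le C_n\,diam(X)\,area(V).\qquad∎$$

**Example 6.1.** Multiply the length of the Hopf fibers of the unit 3-sphere by $T\ge1$. The volume becomes $2\pi^2T$, and the diameter stays bounded by Chow's theorem. By Theorem 3, every closed minimal surface in this Berger sphere has area at least $cT$. This is the simplest counterexample to (1.3).

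*Proof of Theorem 4.* Let $\mathbf i,\mathbf j,\mathbf k,\mathbf e$ be a basis of the Lie algebra of $S^3\times S^1$, where $\mathbf e$ is central, $[\mathbf i,\mathbf j]=2\mathbf k$, and similarly for cyclic permutations. Take the left-invariant metric with orthonormal basis
$$e_1=\mathbf i,\qquad e_2=\mathbf j+\mathbf e,\qquad e_3=\mathbf k/T,\qquad e_4=\mathbf j/T^2 .$$
Its volume is a constant times $T^3$. Its diameter is bounded, since $e_1$ and $e_2$ generate the Lie algebra.

The nonzero brackets are
$$[e_1,e_2]=2Te_3,\qquad [e_1,e_3]=-2Te_4,$$
$$[e_2,e_3]=\frac2Te_1,\qquad [e_1,e_4]=\frac2Te_3,\qquad [e_3,e_4]=-\frac2{T^3}e_1 .$$
The scalar curvature is a quadratic form in the structure constants, so it is at least $-CT^2$.

Take the product with a round 2-sphere of radius $\epsilon/T$ and a fixed flat torus of dimension $n-6$. For a small fixed $\epsilon$, the product has scalar curvature at least $T^2$. It is homogeneous, its diameter is bounded, and its volume is comparable to $T$. By Theorem 3 we have $\mathcal A\ge cT$.

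After rescaling to unit volume, we obtain $\mathcal A\ge cT^{1/n}$ and scalar curvature at least $cT^{2+2/n}$. ∎
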